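\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\title{The maximal diameter of projective hypersurfaces of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{mythm}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheorem{myprop}{Proposition}
\newtheorem{mycor}{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}
\newtheorem{myrem}{Remark}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\def\reg{\mathrm{reg}}
\begin{document}
\maketitle

\begin{abstract}
We study the largest intrinsic diameter $D_n(d)$ of a smooth hypersurface of degree $d$ in $\P^{n+1}$, for the Fubini--Study metric in which a line has diameter $\pi/2$. We show that $D_n(d)/d$ tends to $\pi/(2n)$ in every sufficiently large dimension $n$, and that its limit points lie between $\pi/(2n)$ and $\pi/n$ for every $n\geq2$. The proof bounds the diameter by the Lelong numbers, along divisors, of the limit current of the hypersurfaces.
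\end{abstract}

\section{Introduction}
The volume of a projective manifold in the Fubini--Study metric is determined by its degree. Its intrinsic diameter is not. Bogomolov \cite{Bog94} proved that the diameters of smooth plane curves are unbounded, and Feng and Schumacher \cite{FS99} then bounded them in terms of the degree. In every dimension, the mean curvature estimates of Topping \cite{Top08} and Wu--Zheng \cite{WZ11} give a bound which is linear in the degree, with a constant depending on the dimension.

These works leave open the actual growth of the diameter. We address this question for hypersurfaces of dimension $n\geq2$. Normalise the metric so that a line has diameter $\pi/2$. Its K\"ahler form is then $\pi\omega$, where $\omega$ has integral $1$ on a line. Set
$$D_n(d):=\sup\{\diam X:\ X\subset\P^{n+1}\text{ is a smooth hypersurface of degree }d\},$$
distances being measured along $X$.

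A long hypersurface can be made of $d$ nearly coincident hyperplanes, each attached to the next along a divisor. Any $n$ of these divisors meet, so a path can cross $n$ sheets at a cost of at most $\pi/2$. We prove that in large dimension no hypersurface does asymptotically better.

\medskip\noindent
{\bf Main Theorem.} {\it There is an absolute constant $n_0$ such that
$$\lim_{d\to\infty}\frac{D_n(d)}{d}=\frac{\pi}{2n}\qquad\text{for every }n\geq n_0.$$
For every $n\geq2$, all limit points of $D_n(d)/d$ lie in $[\frac{\pi}{2n},\frac{\pi}{n}]$.}

\medskip
The proof gives $n_0=20^8$, a value we have not optimised. For $2\leq n<n_0$ we do not determine the limit. The upper bounds come from a more precise statement, which shows that long hypersurfaces must concentrate on fixed divisors.

\medskip\noindent
{\bf Theorem A.} {\it Let $n\geq2$ and let $X_\nu\subset\P^{n+1}$ be smooth hypersurfaces of degrees $d_\nu\to\infty$. Assume that $d_\nu^{-1}[X_\nu]$ converges to a current $\Theta$ with Siu decomposition $\sum a_i[Y_i]+R$. Then
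$$\limsup_{\nu\to\infty}\frac{\diam X_\nu}{d_\nu}\leq\frac{\pi}{n}\sum_i a_i\deg Y_i.$$
If $n\geq n_0$, or if all the $Y_i$ are normal, then $\pi/n$ can be replaced by $\pi/(2n)$.}

\medskip
The tool which produces the factor $1/n$ is topological.

\medskip\noindent
{\bf Main technical lemma.} {\it Let $W\subset\P^{n+1}$ be a compact submanifold with boundary of codimension zero, and let $C>0$. There is a constant $\Lambda$ with the following property. Let $X$ be a smooth hypersurface and $\rho$ a smooth function on $X$ with $|d\rho|\leq1$. Assume that the regular values $s\in\rho(X)$ for which $\rho^{-1}(s)$ lies in $W$ and has volume at most $C$ form a set of measure larger than $\Lambda$. Then $\omega$ is exact on $X\setminus W$.}

\medskip
The proof of Theorem A runs as follows. We look at $X_\nu$ near a random level of a distance function and pass to the limit, in the manner of Benjamini and Schramm \cite{BS01}. Since $X_\nu$ cannot be covered by $n$ open sets on which $\omega$ is exact, any $n$ level sets of the limit pass through a common point of $\P^{n+1}$. Since $X_\nu$ is embedded, the $n$ germs of divisors found at this point share branches pairwise, and the shared branches can be taken in the $Y_i$. The monotonicity formula then gives the constant $\pi/n$. To gain the last factor $2$ we count sheets over each $Y_i$. When $Y_i$ is not normal, this count needs an estimate on the diameter of $Y_i$ itself, and only here do we use that $n$ is large.

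Section 2 contains the monotonicity formula and the estimates for a fixed hypersurface. In Section 3 we construct the limit objects and their sheets. Section 4 proves the Main technical lemma. In Section 5 we prove Theorem A, construct long hypersurfaces and deduce the Main Theorem.

Throughout, $n\geq2$, $\P=\P^{n+1}$ and $d^c=i(\overline\partial-\partial)$. The \emph{mass} of a piece of hypersurface is the integral of $\omega^n$ over it. For an interval $J$ we write $J^r=\{t:\dist(t,J)<r\}$.

\section{Lipschitz functions on hypersurfaces}
We begin with a form of Lelong's monotonicity formula which keeps track of a Lipschitz function.

\begin{mydef}
A \emph{levelled hypersurface} consists of a normal complex space $Z$ of pure dimension $n$, a holomorphic map $\sigma:Z\to\P$ with discrete fibres, and a proper continuous function $\rho:Z\to\R$ which is locally $1$-Lipschitz for the pulled back metric outside a nowhere dense analytic subset. Its \emph{measure} is the measure $\mu=(\sigma,\rho)_*\sigma^*\omega^n$ on $\P\times\R$.
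\end{mydef}

\begin{mylem}\label{mono}
Let $\mu$ be the measure of a levelled hypersurface, let $x\in\P$ and let $J$ be a compact interval. Then $\mu(B(x,r)\times J^r)/\sin^{2n}r$ is nondecreasing on $(0,\pi/2]$, and it is at least the number of points of $\sigma^{-1}(x)\cap\rho^{-1}(J)$. In particular
\begin{equation}\label{dens}
\mu\big(B(x,r)\times(t-r,t+r)\big)\geq\sin^{2n}r\quad\text{for }(x,t)\in\supp\mu,\ 0<r\leq\pi/2.
\end{equation}
\end{mylem}
\begin{proof}
Put $v=\dist(x,\sigma(\cdot))$ and $s=\max(v,\dist(\rho,J))$. The function $s$ is proper, $|ds|\leq1$, and $V(r):=\mu(B(x,r)\times J^r)$ is the mass of $\{s<r\}$. On $\{v<\pi/2\}$ we have $2\pi\omega=d(\tan v\,d^cv)$. For real $1$-forms we have $|\alpha\wedge\beta\wedge\omega^{n-1}|\leq\frac{\pi}{n}|\alpha||\beta|\omega^n$. Let $\chi$ be smooth, nonincreasing, constant near $0$ and zero near $[\pi/2,\infty)$. On a resolution of $Z$ the function $s$ is locally Lipschitz, and Stokes' formula gives
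$$\int|\chi'|V\,dr=\int\chi(s)\,\omega^n\leq\frac1{2n}\int|\chi'(s)|\tan s\ \omega^n=\frac1{2n}\int|\chi'|\tan r\ dV.$$
Thus $dV\geq2nV\cot r\,dr$, which is the monotonicity. If $m$ points of $\sigma^{-1}(x)$ have their level in the interior of $J$, then $s=v$ near them, and Lelong's inequality gives $\liminf_{r\to0}V(r)/r^{2n}\geq m$. In general, enlarge $J$ by $\eps$, replace $r$ by $r-\eps$ and let $\eps\to0$.
\end{proof}

In the rest of this section, $Y\subset\P$ is an irreducible hypersurface of degree $e$, with normalisation $\sigma:\hat Y\to Y$. Let $\Delta(Y)$ be the intrinsic diameter of $Y_\reg$, and let $u$ be the distance in $Y_\reg$ from some point. On a resolution of $Y$, the function $u$ extends to a Lipschitz function which is constant on the fibres over $\hat Y$, since these are connected and the pulled back metric vanishes on them. Hence $u$ extends continuously to $\hat Y$, and $(\hat Y,\sigma,u)$ is a levelled hypersurface.

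We use the isoholonomic inequality (\cite{Mon90}, \cite[\S5.2]{HS23}). It says that a closed rectifiable curve in $\P$ which bounds a chain with $\int\omega\equiv a\pmod1$, where $0\leq a\leq1$, has length at least
$$\phi(a):=2\pi\sqrt{a(1-a)}.$$
Extend $\phi$ with period $1$. It is a concave nondecreasing function of $\dist(a,\Z)$ and vanishes at $0$, so it is subadditive. An integral $1$-cycle is a countable sum of closed curves whose lengths add up \cite[4.2.25]{Fed69}, so the inequality holds for integral $1$-cycles.

\begin{mylem}\label{curve}
Let $C$ be a general plane section of $Y$ and let $0<\eps\leq1$. Then
$$\osc_Cu\leq\frac{\pi e}2\quad\text{and}\quad\osc_Cu\leq\frac{\pi e\eps}2+\frac1{\pi\eps}\int_C|\nabla_Cu|\,dA.$$
In particular $\Delta(Y)\leq\pi e/2$.
\end{mylem}
\begin{proof}
The curve $C$ is irreducible by Bertini's theorem, and we work on its normalisation. Let $a(t)=\int_{\{u<t\}}\omega$ and let $\ell(t)$ be the perimeter of $\{u<t\}$. The function $a$ is strictly increasing on $u(C)$. The coarea formula and the isoholonomic inequality give $\pi a'\geq\ell\geq\phi(a)$ almost everywhere.

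Define an increasing function $\Psi:u(C)\to[0,\pi e/2]$ by $\Psi=j\pi/2+\theta$ if $a=j+\sin^2\theta$, with $j\in\Z$ and $0\leq\theta<\pi/2$. Then $\phi(a)=\pi|\sin2\Psi|$, which vanishes for finitely many $t$, and $a'=|\sin2\Psi|\,\Psi'$. Hence $\Psi'\geq1$ almost everywhere. This gives the first inequality. It also shows that $\{t:|\sin2\Psi|\leq\eps\}$ has measure at most $e\arcsin\eps\leq\pi e\eps/2$. On the rest of $u(C)$ we have $\ell\geq\pi\eps$, while $\int\ell\,dt=\int_C|\nabla_Cu|\,dA$. This gives the second inequality. Finally, two general points of $Y$ lie on a general plane section.
\end{proof}

In high dimension the bound $\pi e/2$ can be improved. We treat large and small degrees separately.

\begin{myprop}\label{large}
We have $\Delta(Y)\leq\pi+9n^{-1/8}e$.
\end{myprop}
\begin{proof}
By Crofton's formula, the mean of $\int_C|\nabla_Cu|^2dA$ over all planes is $\int_Ydu\wedge d^cu\wedge\omega^{n-1}\leq\pi e/n$. Since $C$ has area $\pi e$, the mean of $\int_C|\nabla_Cu|\,dA$ is at most $\pi e/\sqrt n$. By Lemma \ref{curve} with $\eps=n^{-1/4}$, the mean of $\osc_Cu$ is at most $3en^{-1/4}$.

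Choose $p_1,\dots,p_4\in\P$ independently and uniformly. Choose $y$ uniformly among the $e$ points of $Y$ on the line $p_1p_2$, and $y'$ likewise on $p_3p_4$. Then $y,y'$ are independent with law $\omega^n/e$. The sections by the planes $p_1p_2p_3$ and $p_2p_3p_4$ almost surely meet in $Y_\reg$, so the mean of $|u(y)-u(y')|$ is at most $6en^{-1/4}$. Hence there is $c\in u(\hat Y)$ with
$$\int_Y|u-c|\,\omega^n\leq6e^2n^{-1/4}.$$
By \eqref{dens}, the set $\{|u-t|<\pi/2\}$ has mass at least $1$ for each $t\in u(\hat Y)$. On this set $|u-c|\geq(|t-c|-\pi/2)_+$. Integrating in $t$, we obtain
$$\tfrac14(\osc u-\pi)_+^2\leq\int_{u(\hat Y)}\Big(|t-c|-\frac\pi2\Big)_+dt\leq\pi\int_Y|u-c|\,\omega^n\leq6\pi e^2n^{-1/4}.$$
We conclude since $\sqrt{24\pi}<9$.
\end{proof}

\begin{myprop}\label{small}
If $e(e+1)\leq n+1$, then $\Delta(Y)\leq\pi$ and $H^1(\hat Y,\Z)=0$.
\end{myprop}
\begin{proof}
Call a \emph{line} of $\hat Y$ a curve of degree one for $\sigma^*\mathcal O(1)$. It maps isomorphically onto a line of $\P$. Let $\mathcal R\subset\hat Y^2$ be the set of pairs which are equal or joined by a chain of at most two lines. It is Zariski closed, since the Chow variety is projective.

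For $p\in Y$, the condition that $z\in\P$ be equal to $p$ or joined to $p$ by a line of $Y$ is given by $e$ homogeneous equations in $z$. So for any $p_0,\dots,p_e\in Y_\reg$ there is a point $z$ satisfying all these conditions. The lines $p_kz$ meet $Y_\reg$, so they lift to $\hat Y$. Since $\sigma^{-1}(z)$ has at most $e$ points, two of the lifts meet, and some pair $(p_k,p_l)$ with $k\neq l$ lies in $\mathcal R$. As $Y_\reg^{e+1}$ is irreducible, $\mathcal R=\hat Y^2$. The oscillation of $u$ on a line meeting $Y_\reg$ is at most $\pi/2$, so $\Delta(Y)\leq\pi$.

The second assertion follows from a standard argument on chain connected varieties (cf.\ \cite{Cam91}). Fix $p\in\hat Y$. The chains $(L,z,L',q)$ with $p,z\in L$ and $z,q\in L'$ form a projective variety. Let $G$ be a resolution of a component on which $q:G\to\hat Y$ is surjective. Two sections of a $\P^1$-bundle induce the same map on $H_1$, so $q_*=z_*=p_*=0$ on $H_1(G)$. Since $\hat Y$ is normal, the image of $\pi_1(G)$ has finite index in $\pi_1(\hat Y)$. Thus $H_1(\hat Y,\Z)$ is finite.
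\end{proof}

\section{Limit measures and their sheets}
From now on $X_\nu$, $\Theta$, $a_i$ and $Y_i$ are as in Theorem A. We assume that the upper limit in that theorem is positive, and we pass to a subsequence along which it is a limit. By smoothing distance functions, we find smooth functions $\rho_\nu$ on $X_\nu$ with $|d\rho_\nu|\leq1$ and with image $[0,L_\nu]$, where $|L_\nu-\diam X_\nu|\leq1$. Then $L_\nu\to\infty$, and $d_\nu/L_\nu$ has a finite limit $\delta$. We have to bound $1/\delta$.

Let $\mu_{\nu,s}$ be the measure of the levelled hypersurface $(X_\nu,\rho_\nu-s)$. Let $\bP_\nu$ be its law when $s$ is uniform in $[0,L_\nu]$. This is a probability measure on the Polish space of Radon measures on $\P\times\R$, with the vague topology. The mean of $\mu_{\nu,s}(\P\times[-T,T])$ is at most $2Td_\nu/L_\nu$, so the sequence $\bP_\nu$ is tight. After extraction it converges to a probability measure $\bP$. Since $L_\nu\to\infty$, the measure $\bP$ is invariant under the translations of $\R$. Writing $\bE$ for the expectation, we have by lower semicontinuity
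\begin{equation}\label{mean}
\bE\,\mu\leq\delta\,(\Theta\wedge\omega^n)\otimes dt.
\end{equation}

Let $\cS$ be the support of $\bP$. It has the following two properties.
\begin{itemize}
\item[(S1)] For each neighbourhood $\mathcal U$ of a point of $\cS$, the Lebesgue measure of $\{s\in[0,L_\nu]:\mu_{\nu,s}\in\mathcal U\}$ tends to infinity. Hence any $\mu,\mu'\in\cS$ are limits of sequences $\mu_{\nu,s_\nu}$ and $\mu_{\nu,s'_\nu}$ with $|s_\nu-s'_\nu|\to\infty$.
\item[(S2)] Every $\mu\in\cS$ satisfies \eqref{dens}, which passes to vague limits. A compact set disjoint from $\supp\mu$ is disjoint from the support of every measure which satisfies \eqref{dens} and is close enough to $\mu$.
\end{itemize}

The fibres of $\supp\mu\to\P$ are locally finite. Indeed, suppose that the fibre over $x$ has $m$ points in a compact interval $J$. By \eqref{dens}, $\mu(B(x,r)\times J^r)\geq m\sin^{2n}r$ for small $r$. The monotonicity for $\mu_{\nu,s_\nu}$ then gives $m\leq\mu(\P\times J^{2})$.

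\begin{mydef}
A \emph{box} for $\mu\in\cS$ is a product $B\times I$ of an open ball and a bounded open interval such that $\overline B\times\partial I$ is disjoint from $\supp\mu$.
\end{mydef}

Every point lies in arbitrarily small boxes. Let $B\times I$ be a box and let $\mu_{\nu,s_\nu}\to\mu$. By (S2), for large $\nu$ the set
$$Z_\nu=\{z\in X_\nu\cap B:\ \rho_\nu(z)-s_\nu\in I\}$$
is a closed hypersurface of $B$, of bounded mass. By Bishop's compactness theorem \cite[\S16.1]{Chi89}, every limit of the currents $[Z_\nu]$ is an effective divisor $D$. The measure $[D]\wedge\omega^n$ is the projection of $\mu|_{B\times I}$, and it determines $D$. So the whole sequence converges to a divisor $D_\mu(B\times I)$. We denote by $D_\mu(x,t)$ the germ at $x$ of this divisor for a small box containing $(x,t)$. It is nonzero exactly when $(x,t)\in\supp\mu$.

\begin{mylem}\label{share}
Let $\mu\in\cS$. For $\bP$-almost every $\mu'$ the following holds. Whenever $(x,t)\in\supp\mu$ and $(x,t')\in\supp\mu'$, the germs $D_\mu(x,t)$ and $D_{\mu'}(x,t')$ have a common branch contained in some $Y_i$.
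\end{mylem}
\begin{proof}
Let $\mu'\in\cS$. By (S1), the two germs are limits of hypersurfaces $Z_\nu,Z'_\nu\subset X_\nu$ on which $\rho_\nu$ takes different values. Thus $Z_\nu\cap Z'_\nu=\emptyset$. Their Weierstrass polynomials converge near $x$ to equations $f,f'$ of the two germs. If $f$ and $f'$ had no common factor, then $(f,f')$ would have an isolated zero on a general plane through $x$. Such a zero persists under perturbation, which is a contradiction. So the germs have a common branch.

The projection $A\subset\P$ of $\supp\mu$ is a countable union of locally closed hypersurfaces. By Siu's theorem \cite{Siu74}, an irreducible locally closed hypersurface charged by $\Theta$ lies in some $Y_i$. Hence \eqref{mean} gives $\mu'((A\setminus\bigcup Y_i)\times\R)=0$ for almost every $\mu'$. For such $\mu'$, every common branch lies in some $Y_i$.
\end{proof}

Now fix $Y=Y_i$, with degree $e$ and coefficient $a=a_i$. The points $y\in\hat Y$ are the branches of $Y$. For $\mu\in\cS$, let $m_y=m_{\mu,y}$ be the locally finite measure on $\R$ whose atom at $t$ is the multiplicity of the branch $y$ in $D_\mu(\sigma(y),t)$.

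\begin{mylem}\label{sheets}
{\rm(1)} For each compact interval $J$, possibly a point, $m_{\mu,y}(J)$ is upper semicontinuous on $\cS\times\hat Y$.

{\rm(2)} For each $\mu\in\cS$ there is an unramified covering $S\to\hat Y$, possibly empty, and a function $\rho$ which makes $S$ a levelled hypersurface with measure $\mu|_{Y\times\R}$. The values of $\rho$ over $y$ are the atoms of $m_y$, with multiplicity. If $H^1(\hat Y,\Z)=0$, the covering is trivial.
\end{mylem}
\begin{proof}
For a box $B\times I$, the number $m_y(I)$ is the coefficient in $D_\mu(B\times I)$ of the component of $Y\cap B$ determined by $y$. So it is locally constant on $\sigma^{-1}(B)$.

For (1), choose a box with $\sigma(y)\in B$, $J\subset I$ and $m_y(I)=m_y(J)$. If $\mu_k\to\mu$ in $\cS$, it is a box for $\mu_k$ when $k$ is large, and $D_{\mu_k}(B\times I)\to D_\mu(B\times I)$. The coefficient of a fixed component can only increase in the limit.

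For (2), choose a small ball $B$ and a level $c$ such that $\overline B\times\{c\}$ is disjoint from $\supp\mu$. Let $U$ be a connected component of $\sigma^{-1}(B)$. For $y\in U$, list the atoms of $m_y$ with multiplicity as
$$\cdots\leq\rho_{-1}(y)\leq\rho_0(y)<c<\rho_1(y)\leq\rho_2(y)\leq\cdots,$$
missing terms being $\pm\infty$. By the local constancy above, the functions $\rho_j:U\to[-\infty,\infty]$ are continuous.

We claim that $\rho_j$ is locally $1$-Lipschitz on $Y_\reg$ wherever it is finite. Take a box containing the atom under consideration. By continuity we may discard a nowhere dense analytic subset of $Y$. So we may assume that, in local coordinates $(z,w)$, we have $Y=\{w=0\}$ and the divisor of the box is $q[Y]$. Then $Z_\nu$ is a branched covering of degree $q$ of a polydisc in $z$, whose roots $w_1(z),\dots,w_q(z)$ tend uniformly to $0$. Applying the convergence of divisors to smaller boxes, we see that the ordered values of $\rho_\nu-s_\nu$ over $z$ converge to the $q$ atoms over $z$.

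The plurisubharmonic functions $\sum|w_k|^2$ tend uniformly to $0$. Taking Laplacians, we get $\sum|dw_k|^2\to0$ in $L^1_{\rm loc}$. Almost every real segment in the polydisc avoids all the branch loci. By Fubini's theorem, along a subsequence, the lengths of the $q$ lifts of almost every segment tend to the length of that segment in $Y$. These lifts match the fibres over the two endpoints, and $|d\rho_\nu|\leq1$. So the ordered atoms over the endpoints differ by at most the length of the segment. This proves the claim.

On a resolution of $U$, the function $\rho_j$ therefore has bounded gradient where it is finite. Hence it is finite everywhere or nowhere. The finite $\rho_j$ are the local sheets of $S$. On overlaps the numberings differ by locally constant shifts, so the sheets glue to a covering whose monodromy is a homomorphism $\pi_1(\hat Y)\to\Z$. The function $\rho$ is proper, because a compact subset of $\P\times\R$ is covered by finitely many boxes. The measure of $S$ agrees with $\mu|_{Y\times\R}$ in every box.
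\end{proof}

Write $\Delta=\Delta(Y)$. Lifting paths of $Y_\reg$ to $S$ and using continuity, we get
\begin{equation}\label{transport}
m_y([t,t'])\leq m_{y'}([t-\Delta,t'+\Delta])\qquad\text{for all }y,y'\in\hat Y.
\end{equation}
The measure $\bE\,m_y$ is translation invariant. By \eqref{transport} it equals $\lambda\,dt$, with $\lambda$ independent of $y$. Since $\mu(Y\times J)=\int m_y(J)\,\omega^n$, we have $\bE\,\mu(Y\times J)=\lambda e|J|$, and \eqref{mean} gives
\begin{equation}\label{lambda}
\lambda\leq\delta a.
\end{equation}
Fix $\eta>0$, put $J=[-\eta,\eta]$, and define
$$N(\mu)=\max_{y\in\hat Y}m_y(J),\qquad M(\mu)=\max_{x\in Y}\sum_{\sigma(y)=x}m_y(J).$$
These functions are upper semicontinuous. Moreover $N\leq M$, with equality if $Y$ is normal.

\begin{myprop}\label{count}
We have $\bE M\leq\lambda e(\pi+2\eta)$ and $\bE N\leq\lambda(2\Delta+2\eta)$. If $H^1(\hat Y,\Z)=0$, then $\bE N\leq\lambda(\Delta+2\eta)$.
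\end{myprop}
\begin{proof}
Lemma \ref{mono}, applied to $S$, gives $M\leq\mu(Y\times J^{\pi/2})$. This proves the first bound. The second follows from \eqref{transport} with $y'$ fixed. If $H^1(\hat Y,\Z)=0$, the sheets are global functions on $\hat Y$ of oscillation at most $\Delta$. A given sheet takes a value in $t+J$ only for $t$ in an interval of length at most $\Delta+2\eta$. Hence, for fixed $y'$,
$$\int_0^T\max_ym_y(t+J)\,dt\leq(\Delta+2\eta)\ m_{y'}([-\Delta-\eta,T+\Delta+\eta]).$$
Take expectations, divide by $T$ and let $T\to\infty$.
\end{proof}

\section{Thin level sets}
We first prove the Main technical lemma. The idea is that a long piece of $X$ between two homologous level sets closes up to a cycle of nonzero degree, so that the hyperplane class vanishes on its complement.

\begin{proof}[Proof of the Main technical lemma]
If $\omega^n$ is exact on $W$, fix a smooth primitive $\beta_0$ and put $K=2C\sup_W|\beta_0|$. Otherwise put $K=0$. The cycles $\Gamma_s=\partial\{\rho\leq s\}$ in the statement are integral and have volume at most $C$. So their classes in $H_{2n-1}(W,\R)$ lie in a finite set which depends only on $W$ and $C$. If $\Lambda$ is large, there are four such values $s_1<s_2<s_3<s_4$, with the same class and with successive differences larger than $\pi(K+1)$. Put
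$$A=\rho^{-1}([s_1,s_2]),\qquad A'=\rho^{-1}([s_3,s_4]).$$
Since $X$ is connected, \eqref{dens} shows that $A$ and $A'$ have mass larger than $K$.

We claim that $\omega$ is exact on $\P\setminus(W\cup A)$. If not, this open set contains a $2$-cycle on which $\omega$ has nonzero integral. The Poincar\'e dual of this cycle is a nonzero multiple of the class of $\omega^n$, and it is represented by a form supported in $\P\setminus(W\cup A)$. Hence $\omega^n=d\beta$ near $W\cup A$. In particular $\beta_0$ is defined, and $\beta-\beta_0$ is closed on $W$. As $\partial A$ is homologous to zero in $W$,
$$\int_A\omega^n=\int_{\partial A}\beta=\int_{\partial A}\beta_0\leq K.$$
This is a contradiction. The same argument applies to $A'$.

Since $\partial A\subset W$, the set $X\setminus W$ is the disjoint union of the open subsets $X\setminus(W\cup A)$ and $A\setminus W$. The second is disjoint from $W\cup A'$. Thus $\omega$ is exact on both.
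\end{proof}

We now apply the cup length argument of Lusternik and Schnirelmann.

\begin{myprop}\label{meet}
For any $\mu_1,\dots,\mu_n\in\cS$ and $t_1,\dots,t_n\in\R$, there is $x\in\P$ such that $(x,t_k)\in\supp\mu_k$ for all $k$.
\end{myprop}
\begin{proof}
Since $\cS$ is translation invariant, we may assume that all $t_k$ are zero. Suppose that the compact sets $\{x:(x,0)\in\supp\mu_k\}$ have empty intersection. Choose compact neighbourhoods $W_k$ of them, with smooth boundary and empty intersection.

Fix $k$. For some $\eps>0$, the compact set $\overline{\P\setminus W_k}\times[-\eps,\eps]$ is disjoint from $\supp\mu_k$. By (S1) and (S2), there is a set of $s\in[\eps,L_\nu-\eps]$, whose measure tends to infinity, for which $\{|\rho_\nu-s|\leq\eps\}$ lies in $W_k$ and has uniformly bounded mass. By the coarea formula and Sard's theorem, at least half of the values in each such interval $[s-\eps,s+\eps]$ are regular and have a level set of volume at most some constant $C$. By the Main technical lemma, $\omega$ is exact on $X_\nu\setminus W_k$ for large $\nu$.

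These $n$ open sets cover $X_\nu$, so the class of $\omega^n$ vanishes on $X_\nu$. This is absurd.
\end{proof}

\section{Hypersurfaces of maximal diameter}
Proposition \ref{meet} and Lemma \ref{share} will give $n$ germs which share branches pairwise. They need not all share one branch. The next lemma shows that in this case their total multiplicity is correspondingly larger.

\begin{mylem}\label{comb}
Let $F_1,\dots,F_n$ be finite sets which intersect pairwise. Let $M=\sum|F_k|$, and let $N$ be the largest number of indices $k$ for which $F_k$ contains a given element. Then $3N+M\geq4n$.
\end{mylem}
\begin{proof}
Let $q=\min|F_k|$. Every set meets a fixed set of size $q$, so $N\geq n/q$. Also $M\geq qn$. This proves the lemma unless $q=2$.

Suppose that $q=2$ and that $p$ of the sets have two elements. Then $M\geq3n-p$. These $p$ sets either have a common element or are edges of a triangle. In the first case, let $b$ be a common element, let $\{b,c\}$ be one of the sets, and consider the triple $(b,b,c)$. In the second case, consider the triple of vertices of the triangle. Every $F_k$ contains at least one entry of the triple, and each set of size two contains at least two entries. Hence $3N\geq n+p$.
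\end{proof}

Let $e_i,\lambda_i,N_i,M_i$ be the quantities attached to $Y_i$ in Section 3, for a fixed $\eta>0$.

\begin{myprop}\label{lower}
For $\bP$-almost every $\mu$ we have
$$\sum_iM_i(\mu)\geq n\qquad\text{and}\qquad\sum_i\big(3N_i(\mu)+M_i(\mu)\big)\geq4n.$$
\end{myprop}
\begin{proof}
Let $\cS_q$ be the Borel set of those $\mu\in\cS$ with $N_i(\mu)=0$ for all $i>q$. We have $\sum_iM_i(\mu)\leq\mu(\P\times J^{\pi/2})<\infty$, so the sets $\cS_q$ exhaust $\cS$. Thus almost every $\mu$ lies in the support of $\bP|_{\cS_q}$ for some $q$. Fix such $\mu$ and $q$, and fix distinct levels $t_1,\dots,t_n\in J$.

In any neighbourhood of $\mu$ we can choose $\mu_1,\dots,\mu_n\in\cS_q$ successively, so that the conclusion of Lemma \ref{share} holds for each pair. Let $x$ be given by Proposition \ref{meet}. For $k\neq l$, the germs $D_{\mu_k}(x,t_k)$ and $D_{\mu_l}(x,t_l)$ have a common branch $y_{kl}$ in some $Y_i$. We have $i\leq q$, because $\mu_k\in\cS_q$ and $t_k\in J$.

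Now shrink the neighbourhood. Since $\hat Y_1\sqcup\dots\sqcup\hat Y_q$ is compact, we may assume that $x$ and the $y_{kl}$ converge. We keep the same names for the limits. By Lemma \ref{sheets}(1), the measure $m_{\mu,y_{kl}}$ charges both $t_k$ and $t_l$. So the sets
$$F_k=\{y\in\hat Y_1\sqcup\dots\sqcup\hat Y_q:\ \sigma(y)=x,\ m_{\mu,y}(\{t_k\})>0\}$$
intersect pairwise. They are nonempty since $n\geq2$. As the $t_k$ are distinct, a point $y$ lies in at most $m_{\mu,y}(J)$ of them. Hence $n\leq\sum|F_k|\leq\sum M_i(\mu)$, and no point lies in more than $\sum N_i(\mu)$ of the sets. We conclude by Lemma \ref{comb}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $\Sigma=\sum a_ie_i$. By Propositions \ref{lower} and \ref{count} and by \eqref{lambda},
$$n\leq\sum\bE M_i\leq(\pi+2\eta)\,\delta\,\Sigma.$$
Letting $\eta\to0$, we get $1/\delta\leq\pi\Sigma/n$. This is the first assertion.

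Now assume that $n\geq n_0=20^8$, or that all the $Y_i$ are normal. We claim that for every $i$,
\begin{equation}\label{each}
\bE(3N_i+M_i)\leq(2\pi+8\eta)\lambda_ie_i.
\end{equation}
There are three cases, and in each we apply Proposition \ref{count}.
\begin{itemize}
\item Suppose that $Y_i$ is normal. This includes hyperplanes and irreducible quadrics. Then $M_i=N_i$, and $H^1(Y_i,\Z)=0$ by the Lefschetz hyperplane theorem. By Lemma \ref{curve}, the left side of \eqref{each} is at most $4\lambda_i(\pi e_i/2+2\eta)$.
\item Suppose that $n\geq n_0$ and $3\leq e_i<60$. By Proposition \ref{small}, the left side is at most $3\lambda_i(\pi+2\eta)+\lambda_ie_i(\pi+2\eta)$.
\item Suppose that $n\geq n_0$ and $e_i\geq60$. By Proposition \ref{large},
$$\Delta(Y_i)\leq\Big(\frac{\pi}{60}+\frac9{20}\Big)e_i\leq\frac{\pi e_i}6.$$
The left side is at most $3\lambda_i(\pi e_i/3+2\eta)+\lambda_ie_i(\pi+2\eta)$.
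\end{itemize}
This proves \eqref{each}. Summing over $i$ and using Proposition \ref{lower} and \eqref{lambda}, we obtain $4n\leq(2\pi+8\eta)\,\delta\,\Sigma$. Letting $\eta\to0$ gives $1/\delta\leq\pi\Sigma/(2n)$.
\end{proof}

It remains to construct long hypersurfaces. We use a polynomial with widely separated coefficients, as in Viro's patchworking.

\begin{myprop}\label{example}
For all $d\geq1$ we have $D_n(d)\geq\frac\pi2\lfloor\frac{d-1}n\rfloor$.
\end{myprop}
\begin{proof}
Take coordinates $[x_0:\dots:x_n:y]$, with the indices of $x$ read modulo $n+1$. For $0<\eps<1/d$, consider the hypersurface
$$y^d+\sum_{k=1}^d\eps^{k^2}x_k^{\,k}\,y^{d-k}=0.$$
On it $x\neq0$, and we normalise $|x|=1$. Then $|y|\leq2\eps$, since otherwise the first term dominates. If $|y|=\eps^{2k}$ with $1\leq k\leq d$, the moduli of the terms are proportional to $\eps^{(j-k)^2}|x_j|^j$ for $0\leq j\leq d$. Hence $|x_k|^k\leq d\eps$. The hypersurface has a point with $y=0$. Since the sum of the roots in $y$ is $-\eps x_1$, it also has a point with $|y|\geq\eps/d>\eps^2$.

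Let $X$ be a smooth hypersurface sufficiently close to this one. It satisfies the same two upper bounds with the constants doubled. It has a point with $|y|>\eps^2$ and a point with $|y|<\eps^{2d}$. A path in $X$ between these points crosses the sets $\{|y|=\eps^{2k}\}$ for $k=1,\dots,d$ in order. So it passes, in this order, within a distance $o(1)$ of the spaces $H_k=\{y=x_k=0\}$, uniformly as $\eps\to0$.

By cyclic symmetry it suffices to show that $\sum_{k<n}\dist(p_k,p_{k+1})\geq\pi/2$ whenever $p_k\in H_k$ for $0\leq k\leq n$. Let $v_k\in\R^{n+1}$ be the unit vector whose $j$-th coordinate is $-|x_j(p_k)|$ for $j<k$ and $|x_j(p_k)|$ for $j\geq k$. Since $x_k(p_k)=0$, we have
$$\langle v_k,v_{k+1}\rangle\geq\cos\dist(p_k,p_{k+1}),\qquad\langle v_0,v_n\rangle\leq0.$$
The triangle inequality on the sphere concludes the proof.
\end{proof}

\begin{mythm}[Main Theorem]
For every $n\geq2$, the limit points of $D_n(d)/d$ lie in $[\frac\pi{2n},\frac\pi n]$. For $n\geq20^8$, the sequence converges to $\frac\pi{2n}$.
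\end{mythm}
\begin{proof}
The lower bound is Proposition \ref{example}. The number $D_n(d)$ is finite by Lemma \ref{curve}. Choose smooth hypersurfaces $X_\nu$ with $d_\nu\to\infty$ such that $\diam X_\nu/d_\nu$ tends to the upper limit of $D_n(d)/d$. After extraction, $d_\nu^{-1}[X_\nu]$ converges to a current of mass $1$. Hence $\sum a_i\deg Y_i\leq1$, and Theorem A gives the upper bounds.
\end{proof}

Theorem A also gives the following statements at once.

\begin{mycor}
Let $X_\nu$ and $\Theta$ be as in Theorem A.

{\rm(1)} If $\Theta$ charges no hypersurface, then $\diam X_\nu=o(d_\nu)$.

{\rm(2)} If $n\geq n_0$ and $\diam X_\nu/D_n(d_\nu)\to1$, then $\Theta=\sum a_i[Y_i]$.
\end{mycor}

\begin{myrem}
The assumption $n\geq n_0$ is used only to prove \eqref{each} for the components $Y_i$ which are not normal. We expect $D_n(d)/d$ to tend to $\pi/(2n)$ in every dimension, but our argument does not prove this for $2\leq n<n_0$.
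\end{myrem}

\end{document}
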